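\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assA}{Assumption A}
\newtheorem*{assB}{Assumption A$'$}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\title[The quantum cavity method on sparse graphs]{Exactness of the quantum cavity method for ferromagnets and lattice bosons on sparse graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
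We study quantum spin ferromagnets and the Bose--Hubbard model on large sparse graphs, at any temperature and in an arbitrary bounded transverse field or potential. We show that the free energy and the ground state energy per vertex are determined by the local weak limit of the graphs. For bounded degrees and any positive symmetry breaking field, the same holds for all local imaginary-time correlations. When the limit is a tree of bounded degree, we prove that the path-integral cavity iteration converges and that the free energy is the Bethe functional of its limit. This confirms the cavity formulas proposed for the transverse field Ising model and the Bose--Hubbard model on random regular graphs, including their ordered phases. For spins we also obtain the Bethe formula on sparse Erd\H{o}s--R\'enyi graphs and configuration models.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem Description}
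We study quantum systems in thermal equilibrium on a finite graph $G=(V,E)$, as the number of vertices grows while the mean degree stays bounded. We treat spins and bosons in parallel.

In the first case each vertex carries a quantum spin $(S^1_v,S^2_v,S^3_v)$, and
\begin{equation}\label{intro:spin}
H_G=-\sum_{uv\in E}\sum_{\alpha=1}^3J_\alpha S^\alpha_uS^\alpha_v-\sum_{v\in V}\mu_vS^3_v,\qquad J_1\ge |J_2|,|J_3|.
\end{equation}
This family contains the transverse field Ising, XY and Heisenberg ferromagnets. After a rotation of one sublattice it also contains the Heisenberg antiferromagnet on bipartite graphs. In the second case each vertex carries a bosonic mode $a_v$, with $N_v=a_v^*a_v$, and $H_G$ is the Bose--Hubbard Hamiltonian
\begin{equation}\label{intro:boson}
H_G=-t\sum_{uv\in E}(a_u^*a_v+a_v^*a_u)+\sum_{v\in V}(UN_v^2-\mu_vN_v),\qquad t,U>0.
\end{equation}
In both cases we wish to find the limit of $|V|^{-1}\log\Tr e^{-\beta H_G}$ and of local correlations.

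For classical spins on locally tree-like graphs, the cavity method predicts these limits in terms of a recursion on the limiting tree. Dembo and Montanari \cite{DM} proved the prediction for the Ising ferromagnet at all temperatures; see also \cite{DGH,DMS}. A quantum cavity method, in which messages are functionals of imaginary-time trajectories, was introduced by Laumann, Scardicchio and Sondhi \cite{LSS}. Krzakala, Rosso, Semerjian and Zamponi \cite{KRSZ} used it to solve the transverse field Ising ferromagnet on random regular graphs, and Semerjian, Tarzia and Zamponi \cite{STZ} did the same for \eqref{intro:boson}. Approximate forms of it underlie the theory of disordered magnets and superconductors of Ioffe and M\'ezard \cite{IM}.

These derivations assume that the neighbors of a vertex decorrelate once it is removed, although long cycles still join them. This can be verified where a cluster expansion converges, but the predictions of most interest concern ordered phases and intermediate couplings. Moreover, the boundary of a ball in such a graph is comparable to its volume, so the usual argument for the existence of a thermodynamic limit does not apply. In this article we justify the predictions without any condition on the temperature or on the strength of the interaction.

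\subsection{Discussion of Results}
We add to $H_G$ a symmetry breaking field of strength $h\ge0$, coupled to $S^1_v$ or to $a_v+a_v^*$. The models \eqref{intro:spin} and \eqref{intro:boson} correspond to $h=0$. We regard the numbers $\mu_v$ as marks on the graph.

\subsubsection{Locality}
Theorem \ref{thm:states} shows that for bounded degrees and $h>0$, a local correlation is determined by the ball of radius $r$ around it, up to an error exponentially small in $r$. Theorem \ref{thm:pressure} shows that for every $h\ge0$ the free energy and the ground state energy per vertex converge along locally convergent sequences, under a moment condition on the degrees. Neither result requires the limit to be a tree.

\subsubsection{The cavity equations and the Bethe formula}
On a tree of bounded degree and for $h>0$, the cavity iteration converges, and its limit gives the free energy through the Bethe functional (Theorem \ref{thm:cavity}). The free energy at $h=0$ is obtained by letting $h\downarrow0$. For spins, Theorem \ref{thm:GW} gives the distributional version on Galton--Watson trees of unbounded degree.

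\subsubsection{Method}
We show that inserting one more creation or annihilation operator in a trace multiplies it by a function of $h$ with nonnegative real part on $\{\re h>0\}$. All correlations at complex $h$ are therefore controlled by their values at one large real field. At that field we expand around a polarized state, using a Hilbert space norm on trajectory functionals that accommodates unbounded occupation numbers. Locality and the Bethe formula are established there and then continued in $h$.

\subsection{Related work and outlook}
For spins, the absence of zeros of the partition function in $\{\re h>0\}$ is the theorem of Asano \cite{Asano} and Suzuki and Fisher \cite{SF}. Section \ref{se:complex} follows their contraction argument, in the half-plane language of \cite{LS,BB}, adding operator insertions and the bosonic limit. The use of Lee--Yang theorems to continue properties of correlations from large fields goes back to Lebowitz and Penrose \cite{LP}; see \cite{FR} for quantum spins on lattices and \cite{HMS} for algorithmic consequences. Zero-free regions were applied to graph limits in \cite{BCKL,CF,Regts}.

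Martinelli and Wouts \cite{MW} analyzed the cavity equation of the transverse field Ising model on the regular tree. More recently, Schmidhuber and Zlokapa \cite{SZ} developed a rigorous quantum cavity method for mean-field models such as SYK, and Midha et al.\ \cite{Midha} studied the locality of belief propagation for tensor networks. We are not aware of an earlier proof of the Bethe formula for \eqref{intro:spin} or \eqref{intro:boson} on sparse random graphs at all temperatures, except in the classical case. We do not identify the local limit of the Gibbs states at $h=0$, and for bosons we obtain the cavity equations only for bounded degrees.

Section \ref{se:notation} fixes notation and Section \ref{se:main} states the results, which are proved in Sections \ref{se:complex}--\ref{se:cavity}. Two estimates on systems of fixed size are deferred to the appendices.

\section{Preliminaries and Notation}\label{se:notation}

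Let $\HH=\{z\in\C:\re z>0\}$. We fix $\beta,M\in(0,\infty)$ throughout. Constants $C$ may change from line to line and never depend on the graph.

\subsection{Local convergence of marked graphs}
Graphs are simple and locally finite, and each vertex $v$ has a mark $\mu_v\in[-M,M]$. We write $d_v$ for its degree, $u\sim v$ for adjacency, and $B_r(v)$ for the induced marked ball of radius $r$. Let $\G_*$ be the space of connected rooted marked graphs up to isomorphism. Two of its elements are close if large balls around their roots are isomorphic as rooted graphs, with nearly equal marks. For $\Delta\ge2$, let $\G_*^\Delta$ be the subset with degrees at most $\Delta$.

Finite random marked graphs $G_n$ \emph{converge locally} to a random $(G,o)\in\G_*$ if
\[
\frac1{|G_n|}\sum_{v\in G_n}f(G_n,v)\to\E f(G,o)\quad\text{in probability, for all }f\in C_b(\G_*),
\]
where $(G_n,v)$ stands for the component of $v$. The limit is unimodular, that is, $\E\sum_vF(G,o,v)=\E\sum_vF(G,v,o)$ for measurable $F\ge0$.

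For a law $\rho$ on $\N_0$ with finite mean $\bar\rho>0$, set $\hat\rho(k)=(k+1)\rho(k+1)/\bar\rho$. In the tree $\mathrm{UGW}(\rho)$ the root has offspring law $\rho$ and the other vertices have offspring law $\hat\rho$. It is the local limit of the configuration model with degree law $\rho$, and of the Erd\H{o}s--R\'enyi graph $G(n,c/n)$ when $\rho$ is Poisson$(c)$. This remains true with i.i.d.\ marks. See \cite{AL,vdH} for these facts.

\subsection{Words}
Given a finite alphabet, a \emph{word} is a finite set $\xi=\{(s_1,\alpha_1),\dots,(s_k,\alpha_k)\}$, with times $0<s_1<\dots<s_k<\beta$ and letters $\alpha_i$. We write $|\xi|=k$. The measure $d\xi$ sums over $k\ge0$ and over letters, and integrates over times. In particular the empty word is an atom of mass one. Set
\[
\|f\|_\lambda^2=\int\lambda^{|\xi|}|f(\xi)|^2\,d\xi,\qquad \M=\{f:\|f\|_\lambda<\infty\text{ for all }\lambda>0\}.
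\]
A word $\xi$ can be divided into $d$ labeled parts in $d^{|\xi|}$ ways. Hence
\begin{equation}\label{eq:union}
\int|f(\xi_1\cup\dots\cup\xi_d)|^2\prod_{i=1}^d\lambda_i^{|\xi_i|}d\xi_i=\|f\|^2_{\lambda_1+\dots+\lambda_d}.
\end{equation}

\section{Main results}\label{se:main}

\subsection{Spin and boson models}
Each vertex carries a Hilbert space with orthonormal basis $|n\ra$, a lowering operator $a$, and the operators
\[
N|n\ra=n|n\ra,\qquad X^1=\tfrac12(a+a^*),\qquad X^2=\tfrac1{2i}(a^*-a).
\]
We call $a$ and $a^*$ \emph{ladder operators}. For a finite marked graph, let
\begin{equation}\label{eq:H}
H_G=\sum_{v\in V}\big(UN_v^2-\mu_vN_v-2hX^1_v\big)-\sum_{uv\in E}\sum_\alpha J_\alpha X^\alpha_uX^\alpha_v,\qquad Z_G=\Tr e^{-\beta H_G}.
\end{equation}
One of the following two assumptions is always in force.

\begin{assA}[Spins]
For some $K\in\N$, we have $n\in\{0,\dots,K\}$ and $a|n\ra=\sqrt{n(K-n+1)}\,|n-1\ra$. The alphabet is $\{1,2,3\}$, and $X^3=N-K/2=(a^*a-aa^*)/2$. The parameters satisfy $U\ge0$, $J_1>0$ and $J_1\ge|J_2|,|J_3|$.
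\end{assA}

\begin{assB}[Bosons]
We have $n\in\N_0$ and $a|n\ra=\sqrt n\,|n-1\ra$. The alphabet is $\{1,2\}$, and $U>0$, $J_1=J_2=2t>0$.
\end{assB}

Under Assumption A the $X^\alpha$ are the spin-$K/2$ matrices. Thus \eqref{eq:H} covers \eqref{intro:spin}, up to an additive constant, as well as \eqref{intro:boson}.

An \emph{observable} $O$ of length $k$ consists of times $0\le s_1\le\dots\le s_k\le\beta$ and ladder operators $A_1,\dots,A_k$, each acting at one vertex. We set
\begin{equation}\label{eq:corr}
Z_G(O)=\Tr\big[e^{-(\beta-s_k)H_G}A_k\,e^{-(s_k-s_{k-1})H_G}\cdots A_1e^{-s_1H_G}\big],\qquad \la O\ra_{G,h}=\frac{Z_G(O)}{Z_G}.
\end{equation}
For a word $\xi$, we define $\eta_{G,v}(\xi)$ by the same ratio with $A_i=X_v^{\alpha_i}$. Appendix \ref{ap:dyson} shows that for bosons these traces are given by absolutely convergent Dyson series, and are entire in $h$.

\subsection{Locality of states and free energies}

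\begin{theorem}\label{thm:states}
For every finite $G$ and $h\in\HH$ we have $Z_G\ne0$. Given $\Delta,k,\ell$ and a compact set $\mathcal K\subset\HH$, there are $C<\infty$ and $\theta<1$ with the following property. Let $G,G'$ be finite marked graphs with degrees at most $\Delta$ that have the same ball $B_r(o)$, where $r\ge\ell$. Let $O$ be an observable of length $k$ in $B_\ell(o)$. Then, for $h\in\mathcal K$,
\[
|\la O\ra_{G,h}|\le C,\qquad |\la O\ra_{G,h}-\la O\ra_{G',h}|\le C\theta^r.
\]
\end{theorem}

For $h\in\HH$, correlations on an infinite graph of bounded degree can therefore be defined as limits over balls. Since finite-volume correlations are continuous in the marks, $(G,o)\mapsto\eta_{G,o}(\xi)$ is bounded and continuous on $\G_*^\Delta$. Its vertex averages thus converge along every locally convergent sequence with bounded degrees.

Put $q=1$ under Assumption A and $q=2$ under Assumption A$'$. We call $\{G_n\}$ \emph{uniformly sparse} if
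\[
\lim_{\Delta\to\infty}\limsup_{n\to\infty}\E\Big[\frac1{|G_n|}\sum_vd_v^q\,\mathbf 1_{\{d_v>\Delta\}}\Big]=0.
\]

\begin{theorem}\label{thm:pressure}
Suppose $\{G_n\}$ is uniformly sparse and converges locally to $(G,o)$. For every $h\ge0$, the limits
\[
p(h)=\lim_{n\to\infty}\frac{\log Z_{G_n}}{|G_n|},\qquad \lim_{n\to\infty}\frac{\inf\operatorname{spec}H_{G_n}}{|G_n|}
\]
exist in probability and are constants that depend on $\{G_n\}$ only through the law of $(G,o)$. Moreover $p(0)=\lim_{h\downarrow0}p(h)$.
\end{theorem}

\subsection{The cavity equations}
Let $w_\mu(\xi)$ be the unnormalized trace in \eqref{eq:corr}, with $A_i=X^{\alpha_i}$, for a single vertex with mark $\mu$. Write $J^\xi=\prod_iJ_{\alpha_i}$. For functions in $\M$, define
\begin{align*}
\Gamma_\mu(\eta_1,\dots,\eta_d)(\xi)&=\int w_\mu(\xi\cup\xi_1\cup\dots\cup\xi_d)\prod_{i=1}^dJ^{\xi_i}\eta_i(\xi_i)\,d\xi_i,\\
\mathcal Z_\mu(\eta_1,\dots,\eta_d)&=\Gamma_\mu(\eta_1,\dots,\eta_d)(\emptyset),\qquad [\eta,\eta']=\int J^\xi\eta(\xi)\eta'(\xi)\,d\xi.
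\end{align*}
Let $\Phi_\mu=\Gamma_\mu/\mathcal Z_\mu$. The \emph{cavity equations} on a marked tree are
\begin{equation}\label{eq:cavity}
\eta_{v\to u}=\Phi_{\mu_v}\big((\eta_{u'\to v})_{u'\sim v,\,u'\ne u}\big),\qquad u\sim v.
\end{equation}
For bosons, a change of letters from $X^1,X^2$ to $a,a^*$ turns a word into the record of hops across an edge, which is the variable used in \cite{STZ}.

\begin{theorem}\label{thm:cavity}
Let $h>0$.
\begin{enumerate}
\item[(i)] On any marked tree of bounded degree, iteration of \eqref{eq:cavity} from the messages $\mathbf 1_{\{\xi=\emptyset\}}$ converges, in each norm $\|\cdot\|_\lambda$, to a solution $(\eta_{v\to u})$. The correlation functional of a vertex $v$ of the tree is $\Phi_{\mu_v}((\eta_{u\to v})_{u\sim v})$.
\item[(ii)] Suppose the $G_n$ have uniformly bounded degrees and converge locally to a random tree $(T,o)$. Then, with the solution from (i),
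\begin{equation}\label{eq:bethe}
p(h)=\E\Big[\log\mathcal Z_{\mu_o}\big((\eta_{u\to o})_{u\sim o}\big)-\frac12\sum_{u\sim o}\log[\eta_{u\to o},\eta_{o\to u}]\Big].
\end{equation}
\end{enumerate}
\end{theorem}

For random $d$-regular graphs with a constant mark, all messages equal one function $\eta=\Phi_\mu(\eta,\dots,\eta)$, with $d-1$ arguments. Then $p(h)=\log\mathcal Z_\mu(\eta,\dots,\eta)-\frac d2\log[\eta,\eta]$, with $d$ arguments in the first term.

\begin{theorem}\label{thm:GW}
Suppose Assumption A holds, and $\{G_n\}$ is uniformly sparse and converges locally to $\mathrm{UGW}(\rho)$ with i.i.d.\ marks. For each $h\ge0$ there are i.i.d.\ random elements $\eta,\eta_1,\eta_2,\dots$ of $\M$ such that
\begin{equation}\label{eq:RDE}
\eta\stackrel d=\Phi_\mu(\eta_1,\dots,\eta_{\hat D}),\qquad p(h)=\E\log\mathcal Z_\mu(\eta_1,\dots,\eta_D)-\frac{\bar\rho}2\,\E\log[\eta_1,\eta_2].
\end{equation}
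Here $D\sim\rho$, $\hat D\sim\hat\rho$ and the mark $\mu$ are independent of each other and of the $\eta_i$.
\end{theorem}

\section{Correlations in a complex field}\label{se:complex}

The goal of this section is the following bound, which is uniform in the graph.

\begin{proposition}\label{pr:harnack}
Let $G$ be finite, $h\in\HH$ and $h_0>0$. Then $Z_G\ne0$ at $h$, and every observable of length $k$ satisfies
\begin{equation}\label{eq:harnack}
|\la O\ra_{G,h}|\le\Big(\frac{|h+h_0|+|h-h_0|}{|h+h_0|-|h-h_0|}\Big)^k\la O\ra_{G,h_0}.
\end{equation}
\end{proposition}

We first work with qubits, and write $\sigma^\alpha$ for the Pauli matrices. Identify $\psi\in(\C^2)^{\otimes j}$ with the polynomial $\sum_{n\in\{0,1\}^j}\psi(n)z^n$. Call it \emph{stable} if it has no zero in $\HH^j$ or vanishes identically. By Hurwitz's theorem, limits of stable polynomials are stable. Call it \emph{strictly stable} if, after homogenization in each variable, it has no zero in $(\overline\HH\cup\{\infty\})^j$. The operator $R_\epsilon=\exp(\epsilon\sum_i\sigma^1_i)$, $\epsilon>0$, acts in each variable by
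\[
\psi(z)\mapsto(\cosh\epsilon+z\sinh\epsilon)\,\psi\Big(\frac{\sinh\epsilon+z\cosh\epsilon}{\cosh\epsilon+z\sinh\epsilon}\Big),
\]
so it makes every nonzero stable polynomial strictly stable.

An operator $L$ is \emph{admissible} if $L\otimes\mathrm{Id}$ preserves stability for any number of additional qubits. Products, scalar multiples and limits of admissible operators are admissible. The \emph{kernel} of $L$ is $\sum_{n,n'}L(n,n')z^nw^{n'}$.

\begin{lemma}\label{le:asano}
An operator with a stable kernel is admissible. If $L(y)$ is a holomorphic family of nonzero admissible operators on a connected open set, then $\Tr L(y)$ vanishes either nowhere or identically.
\end{lemma}

\begin{proof}
The \emph{contraction} of $A+Bz+Cw+Dzw$ in the variables $z,w$ is $A+D$, where the coefficients may depend on further variables. Contraction preserves strict stability. Indeed, fix the other variables and put $w=1/z$. Then $Bz^2+(A+D)z+C$ has no zero in $\overline\HH\cup\{\infty\}$. So $B\ne0$, and the sum of the two roots, $-(A+D)/B$, has negative real part. Applying $R_\epsilon$ first and letting $\epsilon\downarrow0$ shows that contraction also preserves stability. The first claim follows, since $(L\otimes\mathrm{Id})\psi$ is obtained by contractions from the product of the kernel and $\psi$.

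If $L$ is admissible, its kernel $(L\otimes\mathrm{Id})\prod_i(1+z_iw_i)$ is stable. If also $L\neq0$, the kernel of $R_\epsilon LR_\epsilon$ is strictly stable. Contracting all pairs $z_i,w_i$ gives $\Tr(R_\epsilon LR_\epsilon)\ne0$. Hurwitz's theorem in $y$ gives the second claim.
\end{proof}

\begin{lemma}\label{le:list}
The following operators are admissible:
\begin{enumerate}
\item[(i)] $\sigma^1$, $e^{sN}$ for real $s$, and $e^{s\sigma^1}$ for $\re s\ge0$;
\item[(ii)] $\exp(\sum_\alpha c_\alpha\sigma^\alpha\otimes\sigma^\alpha)$ for real $c_\alpha$ with $c_1\ge|c_2|,|c_3|$;
\item[(iii)] $b+\sum_{i\in I}a_i$ and $b+\sum_{i\in I}a_i^*$, for $b\in\HH$ and any set $I$ of qubits.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernels in (i) are $z+w$, $1+e^szw$ and $\frac12e^s(1+z)(1+w)+\frac12e^{-s}(1-z)(1-w)$. All three are stable.

For (ii), the Lie product formula reduces the claim to $(c_1,c_2,c_3)=s(1,\pm1,\pm1)$ with $s>0$. Conjugation by $\sigma^1$ on one qubit reverses both signs, so we may assume $c_3=s$. For $c_2=s$, the operator is a multiple of $\mathrm{Id}+c\Pi$, where $\Pi$ exchanges the qubits and $c>0$. The kernel of the latter is
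\begin{equation}\label{eq:kernel}
(1+z_1w_1)(1+z_2w_2)+c(1+z_1w_2)(1+z_2w_1).
\end{equation}
For $c_2=-s$, the operator is a multiple of $\mathrm{Id}+c|\phi\ra\la\phi|$, with $\phi=|00\ra+|11\ra$ and $c>0$. This has the kernel \eqref{eq:kernel} with $z_2$ and $w_2$ interchanged. A zero of \eqref{eq:kernel} in $\HH^4$ would give $g(z_1)=-cg(z_2)$, where $g(z)=(1+zw_1)/(1+zw_2)$. But $g(\HH)$ is a disc or a point and does not contain $0$, so this is impossible by convexity.

For (iii), a nonzero stable $\psi$ is affine in $z_i$ with no root in $\HH$. Hence $\re(\partial_i\psi/\psi)\ge0$ on $\HH^j$. Since $a_i$ acts as $\partial_i$, the first operator is admissible. Conjugation by $\prod_i\sigma^1_i$ gives the second.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:harnack}]
Suppose first that Assumption A holds. Realize each spin on the symmetric subspace of $K$ qubits, so that $a_v$ is the sum of their lowering operators. The projection $P$ onto the product of these subspaces is admissible. Indeed, it is the limit as $s\to\infty$ of $\exp(s\sum(\Pi_{ij}-1))$, where the sum is over pairs of qubits at a common vertex. On the range of $P$,
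\[
-U(X^3_v)^2=\text{const}+\frac U2\sum_{i<j}(\sigma^1_i\sigma^1_j+\sigma^2_i\sigma^2_j),
\]
with the sum over qubits at $v$. This identity extends $H_G$ to an operator on the qubits which commutes with $P$. By Lemma \ref{le:list} and the product formula, $e^{-sH_G}$ is admissible for $s\ge0$ and $h\in\HH$.

By continuity we may assume $0<s_1<\dots<s_k<\beta$. For real $h>0$, the matrix $-H_G$ on the spin space is irreducible with nonnegative off-diagonal entries. To see this, note that
\[
4(J_1X^1_uX^1_v+J_2X^2_uX^2_v)=(J_1+J_2)(a_u^*a_v+a_ua_v^*)+(J_1-J_2)(a_ua_v+a_u^*a_v^*).
\]
So $e^{-sH_G}$ has strictly positive entries for $s>0$. Consequently $Z_G(O_j)>0$ for real $h>0$, where $O_j$ retains only $A_1,\dots,A_j$.

Replace each $A_i$ in $Z_G(O_j)$ by $b_i+A_i$. The result is the trace of an admissible operator, namely $P$ times an invertible one. By Lemma \ref{le:asano} it has no zero with $h,b_1,\dots,b_j\in\HH$. Let all the $b_i$, or all but $b_j$, tend to $0$. By Hurwitz's theorem and the positivity just noted,
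\[
Z_G(O_j)\ne0,\qquad Z_G(O_j)+bZ_G(O_{j-1})\ne0,\qquad h,b\in\HH.
\]
Thus $f_j=Z_G(O_j)/Z_G(O_{j-1})$ is holomorphic on $\HH$, with $\re f_j\ge0$ and $f_j(h_0)>0$. The Schwarz lemma gives
\[
\Big|\frac{f_j(h)-f_j(h_0)}{f_j(h)+f_j(h_0)}\Big|\le\Big|\frac{h-h_0}{h+h_0}\Big|.
\]
This bounds $|f_j(h)|/f_j(h_0)$ by the fraction in \eqref{eq:harnack}. Taking the product over $j$ proves \eqref{eq:harnack}.

Under Assumption A$'$, replace $a$ by the spin-$K/2$ lowering operator divided by $\sqrt K$. This gives a spin model with couplings $J_\alpha/K$ and field $h/\sqrt K$, so \eqref{eq:harnack} holds with the same constant. The matrix elements $\sqrt{n(1-(n-1)/K)}$ increase to $\sqrt n$. By Lemma \ref{le:dyson} and dominated convergence, all traces converge as $K\to\infty$, locally uniformly in $h$. Hurwitz's theorem gives $Z_G\ne0$, and \eqref{eq:harnack} passes to the limit.
\end{proof}

\section{Locality}\label{se:local}

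From now on degrees are at most $\Delta$ unless stated otherwise, and $\lambda_0=\Delta J_1$.

\subsection{Expansion at a large field}
Let $h>0$. Set $m=K/2$ for spins and $m=(h/2U)^{1/3}$ for bosons. Let $Y^1=X^1-m$ and $Y^\alpha=X^\alpha$ for $\alpha\ne1$. Then
\begin{gather*}
H_G=\sum_vH_v^\circ-\sum_{uv\in E}\sum_\alpha J_\alpha Y^\alpha_uY^\alpha_v+J_1m^2|E|,\\
H^\circ_v=UN_v^2-\mu_vN_v-(2h+J_1md_v)X^1_v.
\end{gather*}
Put $Z_v^\circ=\Tr e^{-\beta H^\circ_v}$. Let $\varphi_v(\xi)$ be the normalized one-vertex correlation for $H^\circ_v$, with the operators $Y^{\alpha_i}$ inserted at the times of $\xi$. If the operators of $O$ that act at $v$ are inserted as well, we write $\varphi^O_v(\xi)$. The next lemma is proved in Appendix \ref{ap:small}.

\begin{lemma}\label{le:small}
As $h\to\infty$, $\|\varphi_v\mathbf 1_{\{\xi\ne\emptyset\}}\|_{\lambda_0}\to0$, uniformly in $|\mu_v|\le M$ and $d_v\le\Delta$.
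\end{lemma}

\begin{proposition}\label{pr:large}
There is $h_0>0$ such that the following hold uniformly for $h\in I=[h_0,h_0+1]$.
\begin{enumerate}
\item[(i)] If $O$ acts on the vertex set $A$, then $|\la O\ra_{G,h}|\le C^{|A|}\prod_{v\in A}\|\varphi^O_v\|_{\lambda_0}$. In the setting of Theorem \ref{thm:states}, $|\la O\ra_{G,h}-\la O\ra_{G',h}|\le C_{k,\ell}(2\Delta)^{-r}$.
\item[(ii)] We have $\log Z_G=\sum_v\psi_h(G,v)$. Here $\psi_h$ is bounded, invariant under isomorphism and continuous in the marks, and $|\psi_h(G,o)-\psi_h(G',o)|\le C(2\Delta)^{-r}$ whenever $G$ and $G'$ have the same ball $B_r(o)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Expand the trace in the terms $Y^\alpha_uY^\alpha_v$. This assigns a word $\xi_e$ to each edge. Let $F$ be the set of edges with a nonempty word. We obtain
\begin{gather*}
Z_G(O)=e^{-\beta J_1m^2|E|}\prod_vZ_v^\circ\sum_{F\subset E}W^O(F),\\
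W^O(F)=\int\prod_v\varphi^O_v\Big(\bigcup_{e\in F,\,e\ni v}\xi_e\Big)\prod_{e\in F}\mathbf 1_{\{\xi_e\ne\emptyset\}}J^{\xi_e}d\xi_e.
\end{gather*}
Write $W$ for $W^O$ when $O$ is empty. These weights factor over the connected components of $F$.

Choose $C_\Delta$ so that each vertex lies in at most $C_\Delta^j$ connected subgraphs with $j$ vertices. Then choose $\epsilon\in(0,1)$ such that
\begin{equation}\label{eq:eps}
\sum_{j\ge2}\big(2C_\Delta(2\Delta)^\Delta\epsilon\big)^j\le\tfrac12,
\end{equation}
and $h_0$ so that the norm in Lemma \ref{le:small} is at most $\epsilon$ for $h\ge h_0$. Each variable $\xi_e$ occurs in exactly two vertex factors. Apply the Cauchy--Schwarz inequality to one edge variable after another, and use $|J^\xi|\le J_1^{|\xi|}$ and \eqref{eq:union}. With $V(F)$ the set of endpoints of edges of $F$, this gives
\begin{equation}\label{eq:W}
|W^O(F)|\le\epsilon^{|V(F)\setminus A|}\prod_{v\in A}\|\varphi^O_v\|_{\lambda_0}.
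\end{equation}

We now use the standard induction for polymer models \cite{GK}. For $B\subset V$ and complex $|z|\le2\Delta$, let $\Xi_B(z)=\sum_{F:V(F)\subset B}z^{|F|}W(F)$. For $v\in B$,
\begin{equation}\label{eq:recursion}
\frac{\Xi_B}{\Xi_{B\setminus v}}=1+\sum_\gamma z^{|\gamma|}W(\gamma)\frac{\Xi_{B\setminus V(\gamma)}}{\Xi_{B\setminus v}},
\end{equation}
where $\gamma$ runs over nonempty connected edge sets with $v\in V(\gamma)\subset B$. Induction on $|B|$ shows that $\Xi_B\ne0$ and $|\Xi_{B\setminus v}/\Xi_B|\le2$. Indeed, the last ratio in \eqref{eq:recursion} is a product of fewer than $|V(\gamma)|$ ratios covered by the induction hypothesis, so the sum has modulus at most $\frac12$ by \eqref{eq:eps} and \eqref{eq:W}. Also, each term of the sum has order at least $|\gamma|$ in $z$, and $V(\gamma)\subset B_{|\gamma|}(v)$. By induction on $j$, the $j$th Taylor coefficient of $\Xi_{B\setminus v}/\Xi_B$ therefore depends only on $B_{j+1}(v)$ and its intersection with $B$.

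Now $\la O\ra_{G,h}$ is the value at $z=1$ of
\[
f_G(z)=\sum_Fz^{|F|}W^O(F)\frac{\Xi_{V\setminus(A\cup V(F))}(z)}{\Xi_V(z)},
\]
where the sum is over sets $F$ all of whose components meet $A$. The preceding bounds give $|f_G|\le(3/\epsilon)^{|A|}\prod_{v\in A}\|\varphi^O_v\|_{\lambda_0}$ on $|z|\le2\Delta$. By Remark \ref{re:double}, these norms are bounded in terms of $k$. The Taylor coefficients of $f_G$ and $f_{G'}$ agree up to order $r-\ell-1$. Cauchy's estimate completes the proof of (i).

For (ii), note that $z\,\Xi_V'/\Xi_V=\sum_vg_v(z)$, where
\[
g_v(z)=\sum_{\gamma:\,v\in V(\gamma)}\frac{|\gamma|}{|V(\gamma)|}z^{|\gamma|}W(\gamma)\frac{\Xi_{V\setminus V(\gamma)}}{\Xi_V}.
\]
The function $g_v$ vanishes at $0$ and is bounded by $\Delta$ on $|z|\le2\Delta$. Its $j$th coefficient depends only on $B_{j+1}(v)$. So we may take
\[
\psi_h(G,v)=\log Z_v^\circ-\tfrac12\beta J_1m^2d_v+\int_0^1g_v(z)\frac{dz}z.\qedhere
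\]
\end{proof}

\subsection{Continuation to all fields}

\begin{proof}[Proof of Theorem \ref{thm:states}]
By Propositions \ref{pr:harnack} and \ref{pr:large}(i), $h\mapsto\la O\ra_{G,h}$ is holomorphic on $\HH$ and bounded on compact sets, uniformly in $G$. Choose an open disc that contains $\mathcal K\cup I$ and has compact closure in $\HH$. The difference $\la O\ra_{G,h}-\la O\ra_{G',h}$ is bounded by $C$ on this disc and by $C(2\Delta)^{-r}$ on $I$. The logarithm of its modulus is subharmonic. Hence the difference is at most $C(2\Delta)^{-r\omega(h)}$ in modulus, where $\omega$ is the harmonic measure of $I$ in the disc slit along $I$, extended by $1$ on $I$. Since $\omega$ is bounded away from zero on $\mathcal K$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pressure}]
\emph{Step 1.} Suppose the degrees are bounded. By Proposition \ref{pr:large}(ii), $\psi_h$ extends to a bounded continuous function on $\G_*^\Delta$ for $h\in I$. For $h>0$,
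\[
\log Z_G=\sum_v\pi_h(G,v),\qquad \pi_h(G,v)=\psi_{h_0}(G,v)+2\beta\int_{h_0}^h\la X^1_v\ra_{G,s}\,ds.
\]
By Theorem \ref{thm:states}, $\pi_h$ also extends to a bounded continuous function. So the first limit exists, and
\begin{equation}\label{eq:plocal}
p(h)=\E\pi_h(G,o)\quad(h>0),\qquad p(h)=\E\psi_h(G,o)\quad(h\in I).
\end{equation}
In particular $p$ extends holomorphically to $\HH$. The function $h\mapsto|V|^{-1}\log Z_G$ is convex, and it is even, as one sees by conjugating with $(-1)^{\sum N_v}$. Its derivative on $[0,1]$ therefore lies between $0$ and its value at $1$, which is uniformly bounded. This settles the case $h=0$.

\emph{Step 2.} In general, let $G^\Delta_n$ be obtained by deleting all edges that meet a vertex of degree greater than $\Delta$. These graphs converge locally to the corresponding truncation of $(G,o)$, so Step 1 applies to them. Let $d_v'$ be the number of deleted edges at $v$. Uniform sparsity and local convergence imply
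\[
\lim_{\Delta\to\infty}\limsup_{n\to\infty}\E\Big[\frac1{|G_n|}\sum_v(d'_v)^q\Big]=0.
\]
For spins, the deletion changes $\log Z$ by at most $C\sum_vd'_v$.

For bosons we have $\pm(a_u^*a_v+a_v^*a_u)\le N_u+N_v$. For every $\delta>0$, the sum $H'$ of the deleted terms thus satisfies
\[
\pm H'\le\delta\sum_vN_v^2+\frac{t^2}{4\delta}\sum_v(d_v')^2.
\]
The same edge inequality, together with the vacuum as a trial state, gives $0\le\log Z\le C\sum_v(1+d_v^2)$, locally uniformly in $U>0$ and real $h$. By convexity, $\log Z$ is locally Lipschitz in $U$ and $h$ with a constant of the same form. So for small $\delta$ the deletion changes $\log Z$ by at most $C\delta\sum_v(1+d_v^2)+C\delta^{-1}\sum_v(d'_v)^2$.

Let $n\to\infty$, then $\Delta\to\infty$, and then $\delta\to0$. In both cases it follows that $p(h)$ exists and is the limit of the truncated free energies. The Lipschitz bound in $h$ is preserved.

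\emph{Step 3.} Let $E_0=\inf\operatorname{spec}H_G$ and $\beta\ge1$. For spins, $0\le\log Z_G+\beta E_0\le|V|\log(K+1)$. For bosons $E_0\le0$, so $0\le\log Z_G+\beta E_0\le\log\Tr e^{-H_G}\le C\sum_v(1+d_v^2)$, with $C$ independent of $\beta$. Divide by $\beta|V|$, and let $n\to\infty$ and then $\beta\to\infty$. This gives the second limit.
\end{proof}

\section{The cavity equations and the Bethe formula}\label{se:cavity}

\subsection{Convergence of messages}
By Remark \ref{re:double}, each norm $\|w_\mu\|_\lambda$ is bounded, uniformly in $\mu$ and locally uniformly in $h\in\C$. The Cauchy--Schwarz inequality and \eqref{eq:union} give
\begin{equation}\label{eq:continuity}
\|\Gamma_\mu(\eta_1,\dots,\eta_d)\|_\lambda\le\|w_\mu\|_{\lambda+dJ_1}\prod_i\|\eta_i\|_{J_1},\qquad |[\eta,\eta']|\le\|\eta\|_{J_1}\|\eta'\|_{J_1}.
\end{equation}
So these multilinear maps are continuous on $\M$.

Let $(G_i,v_i)$ be disjoint finite rooted graphs and $\eta_i=\eta_{G_i,v_i}$. Form $G$ by joining $v_1,\dots,v_d$ to a new vertex $v$ with mark $\mu$. Form $G'$ from $G_1$ and $G_2$ by joining $v_1$ to $v_2$. Expanding in the new edges gives
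\begin{equation}\label{eq:join}
\eta_{G,v}=\Phi_\mu(\eta_1,\dots,\eta_d),\qquad \mathcal Z_\mu(\eta_1,\dots,\eta_d)=\frac{Z_G}{\prod_iZ_{G_i}},\qquad[\eta_1,\eta_2]=\frac{Z_{G'}}{Z_{G_1}Z_{G_2}}.
\end{equation}
For spins and real $h$ in a bounded set, the terms added to the Hamiltonian have norm $O(1+d)$. Hence
\begin{equation}\label{eq:ratios}
|\log\mathcal Z_\mu(\eta_1,\dots,\eta_d)|\le C(1+d),\qquad|\log[\eta_1,\eta_2]|\le C.
\end{equation}
For bosons and $h>0$, both ratios in \eqref{eq:join} are at least $1$. This is because the expansion in ladder operators has nonnegative terms and $w_\mu(\emptyset)\ge1$.

\begin{proof}[Proof of Theorem \ref{thm:cavity}(i)]
Remove the edge $uv$, and let $T^r_{v\to u}$ be the ball of radius $r$ around $v$ in what remains. Let $\eta^r_{v\to u}$ be its correlation functional at $v$. By \eqref{eq:join}, these functionals for $r=0,1,\dots$ are the successive iterates of \eqref{eq:cavity}. By Theorem \ref{thm:states}, they converge for each word, locally uniformly in $h\in\HH$.

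We next find a dominating function, for $h$ in a compact subset of $\HH$. For spins, H\"older's inequality for traces gives $|\la O\ra_{G,h_0}|\le C^k$. Each $X^\alpha$ is a polynomial of degree at most two in the ladder operators, so \eqref{eq:harnack} yields $|\eta^r_{v\to u}(\xi)|\le C^{|\xi|}$. For bosons, \eqref{eq:harnack} and Proposition \ref{pr:large}(i) yield
\[
|\eta^r_{v\to u}(\xi)|\le C^{|\xi|+1}\max_O\|\varphi^O_v\|_{\lambda_0},
\]
where $O$ runs over the observables at $v$ with the same times as $\xi$. The right side does not depend on $r\ge1$. By Remark \ref{re:double} it belongs to $\M$, with norms bounded uniformly in the mark and degree of $v$.

By dominated convergence, $\eta^r_{v\to u}$ converges in each norm, locally uniformly in $h\in\HH$, and the norms are bounded uniformly over trees. For real $h>0$ the denominators of $\Phi$ are bounded below, as noted above. So \eqref{eq:continuity} allows us to pass to the limit in \eqref{eq:join}, which proves both assertions.
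\end{proof}

\subsection{The Bethe formula}

\begin{proof}[Proof of Theorem \ref{thm:cavity}(ii)]
Let $\mathcal B(h)$ be the right side of \eqref{eq:bethe}, and let $\mathcal B_r(h)$ be the same expression with the messages $\eta^r$.

\emph{Step 1.} We show that $\mathcal B_r\to\mathcal B$ and that $\mathcal B$ extends holomorphically to $\HH$. By \eqref{eq:join}, each argument of a logarithm in $\mathcal B_r$ is a ratio of partition functions. It is therefore holomorphic and nonzero on $\HH$, and positive for $h>0$. Uniformly in $r$ and in the tree, it is bounded on compact sets by \eqref{eq:continuity}, and bounded below at $h_0$. Take the branch of its logarithm that is real for $h>0$. By the Borel--Carath\'eodory inequality, these logarithms are uniformly bounded on compact subsets of $\HH$. They converge for $h>0$ by part (i). The claim follows from Vitali's theorem and bounded convergence.

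\emph{Step 2.} Since $p$ is also holomorphic on $\HH$, it suffices to show $\mathcal B=p$ on $I$. For an edge $e=uv$, let $T^r_e$ be the subtree induced by $T^r_{u\to v}\cup T^r_{v\to u}$. Insert \eqref{eq:join} in $\mathcal B_r$. By unimodularity,
\[
\E\sum_{u\sim o}\log Z_{T^r_{u\to o}}=\E\sum_{u\sim o}\log Z_{T^r_{o\to u}},
\]
so the denominators cancel. This leaves
\[
\mathcal B_r(h)=\E\Big[\log Z_{B_{r+1}(o)}-\frac12\sum_{e\ni o}\log Z_{T^r_e}\Big].
\]
Write each logarithm as a sum of $\psi_h$ over vertices, and use unimodularity again. Since $o\in T^r_e$ exactly when $e$ is an edge of $B_{r+1}(o)$, we get
\[
\mathcal B_r(h)=\E\Big[\sum_{v\in B_{r+1}(o)}\psi_h(B_{r+1}(v),o)-\sum_{e\subset B_{r+1}(o)}\psi_h(T^r_e,o)\Big].
\]
Pair each $v\ne o$ with the first edge $e$ on its path to $o$. The tree $B_{r+1}(v)$ is obtained from $T^r_e$ by adding the descendants of $v$ at distance $r+1$ from $v$. So the two trees have the same ball of radius $r$ around $o$. There are at most $\Delta^{r+2}$ pairs. Proposition \ref{pr:large}(ii) gives
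\[
\big|\mathcal B_r(h)-\E\psi_h(B_{r+1}(o),o)\big|\le C\Delta^{r+2}(2\Delta)^{-r}\to0.
\]
Thus $\mathcal B(h)=\E\psi_h(T,o)$, which equals $p(h)$ by \eqref{eq:plocal}.
\end{proof}

\subsection{Galton--Watson trees}

\begin{proof}[Proof of Theorem \ref{thm:GW}]
Let $\rho_j$ be the law of $\min(D,j)$ and let $h_j=h+1/j$. Let $p_j$ be the limiting free energy for $\mathrm{UGW}(\rho_j)$, with the given law of marks. The messages entering the root of this tree are i.i.d., with a law $Q_j$, and are independent of the degree and mark of the root. Theorem \ref{thm:cavity} gives \eqref{eq:RDE} for $\rho_j$, $h_j$, $Q_j$ and $p_j(h_j)$.

We claim that $p_j(h_j)\to p(h)$. By Step 2 in the proof of Theorem \ref{thm:pressure}, truncation at degree $\Delta$ changes each of these free energies by at most $C\,\E[D\mathbf 1_{\{D>\Delta\}}]$. For fixed $\Delta$, the truncated trees converge in law as $j\to\infty$. By \eqref{eq:plocal}, their free energies converge at each positive field. All the free energies are $\beta K$-Lipschitz in $h$, and the claim follows.

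H\"older's inequality gives $|\eta_{G,v}(\xi)|\le(K/2)^{|\xi|}$ for real $h$. Differentiating in one time variable replaces an operator $X_v^\alpha$ by its commutator with $H_G$, whose norm is at most $C(1+d_v)$. So $\eta_{G,v}$ is Lipschitz in each time, with constant $C(1+d_v)(K/2)^{|\xi|}$. The messages inherit both bounds, and $\hat\rho_j\to\hat\rho$. By the Arzel\`a--Ascoli theorem, $\{Q_j\}$ is tight for uniform convergence on words of each length. Under the first bound, this convergence implies convergence in every norm $\|\cdot\|_\lambda$.

Let $Q$ be a subsequential limit. By \eqref{eq:continuity} and the continuity of $w_\mu$ in $(\mu,h)$, the maps $\Gamma$, $\mathcal Z$ and $[\cdot,\cdot]$ are continuous. By \eqref{eq:ratios}, the denominators stay away from zero for each number of arguments, and the logarithms are dominated by $C(1+D)$. So both identities in \eqref{eq:RDE} pass to the limit, with $\eta\sim Q$.
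\end{proof}

\appendix

\section{Convergence of the bosonic expansions}\label{ap:dyson}

Fix a finite set $V$. For $n\in\N_0^V$ write $|n|=\sum_vn_v$, and let $\mathcal D=U\sum_vN_v^2$ with $U>0$. Let $\bar R(n,n')=\kappa(1+|n|)$ if $\max_v|n_v-n'_v|\le1$, and $\bar R(n,n')=0$ otherwise. Call a matrix $R$ \emph{tame} if $|R|\le\bar R$ entrywise for some $\kappa$. Every bosonic Hamiltonian in this paper has the form $\mathcal D-R$ with $R$ tame, and every inserted operator is tame. Since $\|Re^{-s\mathcal D}\|=O(s^{-1/2})$ as $s\downarrow0$, the semigroup of $\mathcal D-R$ is the sum of its Dyson series in $R$.

\begin{lemma}\label{le:dyson}
Consider a trace as in \eqref{eq:corr}, with generator $\mathcal D-R$ and tame $R,A_1,\dots,A_k$. Its Dyson expansion in the basis $|n\ra$ converges absolutely, with a bound depending only on $|V|,U,\beta,\kappa$ and $k$.
\end{lemma}

\begin{proof}
We may replace $R$ and every $A_i$ by $\bar R$. Let $P_s$ be the sum of the resulting nonnegative series for the semigroup, and let $f_c(n)=e^{c|n|}$. For $c$ in a bounded set,
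\[
\bar Rf_c\le C(1+|n|)f_c\le Cf_{c+1}.
\]
Put $\tau=(k+1)/\beta$. Since $\mathcal D\ge U|n|^2/|V|$, the function $u(s)=e^{C's}f_{c-\tau s}$ satisfies $u'\ge-\mathcal Du+\bar Ru$ on $[0,\beta]$ for large $C'$. Iterating the integral form of this inequality gives $P_sf_c\le e^{C's}f_{c-\tau s}$. The product $L$ inside the trace has $k$ insertions and total time $\beta$, so $Lf_0\le Cf_{-1}$. Thus $\Tr L\le\sum_n(Lf_0)(n)\le C\sum_ne^{-|n|}$.
\end{proof}

In particular, $R$ may be split into finitely many tame terms and the series regrouped at will. This justifies all the expansions used above.

\begin{remark}\label{re:double}
Let $f(\xi)$ be an unnormalized one-vertex trace with generator $H$, in which the letters of $\xi$ insert operators $Y^\alpha$. Then $|f(\xi)|^2$ is a trace over two copies of the vertex. Summing the Dyson series gives
\begin{equation}\label{eq:double}
\|f\|_\lambda^2=\Tr\exp\Big(-\beta\Big(H\otimes1+1\otimes\overline H-\lambda\sum_\alpha Y^\alpha\otimes\overline{Y^\alpha}\Big)\Big),
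\end{equation}
where bars denote entrywise conjugation. If $f$ contains fixed insertions $A_i$, the same identity holds with $A_i\otimes\overline{A_i}$ inserted on the right. Integrating over ladder insertions, with weight $\lambda'$ for each, adds the tame term $-\lambda'(a\otimes a+a^*\otimes a^*)$ to the generator. Hence the quantities
\[
\|w_\mu\|_\lambda,\qquad\sup_{O\text{ of length }k}\|\varphi^O_v\|_\lambda,\qquad\int(\lambda')^{|O|}\|\varphi^O_v\|^2_\lambda\,dO
\]
are finite, where the last integral is over words in the alphabet $\{a,a^*\}$. They are bounded uniformly over bounded sets of fields, marks and degrees. For bosons this follows from Lemma \ref{le:dyson}, and for spins it is immediate.
\end{remark}

\section{Proof of Lemma \ref{le:small}}\label{ap:small}

Let $H^{(2)}=H^\circ_v\otimes1+1\otimes H^\circ_v$ and $S=\lambda_0\sum_\alpha Y^\alpha\otimes\overline{Y^\alpha}$. Since $\varphi_v(\emptyset)=1$, \eqref{eq:double} reduces the lemma to
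\begin{equation}\label{eq:goal}
\frac{\Tr e^{-\beta(H^{(2)}-S)}}{\Tr e^{-\beta H^{(2)}}}\to1.
\end{equation}
We argue along an arbitrary sequence $h\to\infty$, with $|\mu_v|\le M$ and $d_v\le\Delta$.

For spins, $H^\circ_v/2h\to-X^1$. This matrix has a simple ground state $\Omega$, and $\la\Omega,Y^\alpha\Omega\ra=0$ for all $\alpha$. Both Hamiltonians in \eqref{eq:goal} therefore have spectral gaps of order $h$ and ground states tending to $\Omega\otimes\Omega$. By the variational principle, the difference of their ground state energies lies between the expectations of $S$ in the two ground states. These tend to zero, which proves \eqref{eq:goal}.

For bosons, put $b=a-m$, which is unitarily equivalent to $a$. We have
\[
2mX^1=N+m^2-b^*b,\qquad N-m^2=m(b+b^*)+b^*b,\qquad h=2Um^3.
\]
With $c=(\mu_v+J_1d_v/2)/2U$, it follows that, up to an additive constant which cancels in \eqref{eq:goal},
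\begin{equation}\label{eq:rescaled}
\frac{H^\circ_v}{Um^2}=\Big(2+\frac{J_1d_v}{2Um^2}\Big)b^*b+\Big(b+b^*+\frac{b^*b-c}m\Big)^2.
\end{equation}
Work in the number basis of $b$, and let $\mathcal N=b^*b\otimes1+1\otimes b^*b$. In this basis $S$ does not depend on $m$, and $\pm S\le C(1+\mathcal N)$. For $s\in\{0,1\}$, let $L_{m,s}=(H^{(2)}-sS)/Um^2$. Then $L_{m,s}\ge\mathcal N-1$ for large $m$. Let $L$ be the sum of two copies of the oscillator $2b^*b+(b+b^*)^2$. This oscillator has a simple even ground state $\Omega$, so $S$ has zero expectation in $\Omega\otimes\Omega$.

The quadratic forms of $L_{m,s}$ converge to that of $L$ on finitely supported vectors, which form a core for $L$. Conversely, let $\chi_m$ be unit vectors of bounded energy. They have bounded expectation of $\mathcal N$, so along a subsequence they converge in norm to some $\chi$. Each term in \eqref{eq:rescaled} contributes the squared norm of a bounded sequence of vectors. Testing against finitely supported vectors shows that these converge weakly to the corresponding vectors for $L$ and $\chi$. So each term is lower semicontinuous, while the contribution of $S$ tends to zero.

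By the min--max principle, each eigenvalue of $L_{m,s}$ converges to the corresponding eigenvalue of $L$, and the ground states converge to $\Omega\otimes\Omega$ up to phases. Since the ground state energies converge, each of the lower semicontinuous terms converges. The ground states therefore converge also in the form norm of $\mathcal N$, and their expectations of $S$ tend to zero. As for spins, the ground state energies of $H^{(2)}$ and $H^{(2)}-S$ differ by $o(1)$.

Finally, let $\nu_0\le\nu_1\le\cdots$ be the eigenvalues of $\mathcal N$. For some $g>0$ and all large $m$, the $j$th excitation energy of $L_{m,s}$ is at least $\max(g,\nu_j-C)$. The contribution of excited states to each trace, relative to that of the ground state, is thus at most
\[
\sum_{j\ge1}\exp\big(-\beta Um^2\max(g,\nu_j-C)\big)\to0.
\]
This proves \eqref{eq:goal}.\qed

\end{document}
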